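\documentclass{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{result}{Result}

\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Blur}{\mathrm{Blur}}
\newcommand{\Ext}{\mathrm{Ext}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\title{Commitments do not need puzzles:\\ On extrapolating quantum circuits with a classical oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
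\maketitle

\begin{abstract}
One-way puzzles imply quantum commitments, and it is a basic question about the minimal assumption of quantum cryptography whether the converse holds. We show that the converse has no relativizing proof. We construct a classical oracle $O$ relative to which quantum commitments exist and one-way puzzles do not. The commitments are secure against non-uniform circuits of size $2^{\Omega(n)}$ that query $O$ adaptively and in superposition.

Both halves hold in a stronger form. Relative to $O$, a classical randomized polynomial-time algorithm can take any quantum circuit and a prefix of its output, and sample the remaining bits. In particular,
\begin{align*}
\cl{PromiseBPP}^O=\cl{PromiseBQP}^O \quad\text{and}\quad \cl{SampBPP}^O=\cl{SampBQP}^O.
\end{align*}
Nevertheless, $n$-bit keys generate states that remain pseudorandom given $\Omega(n)$ copies.

The construction treats next-bit prediction like a promise problem, in which only typical prefixes must be handled correctly. We complete it using independent random thresholds, adapting the proof of Miloschewsky, Podder and Rudolph that $\cl{PromiseBQP}$ is self-low.
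\end{abstract}

\section{Introduction}

Classical commitments, like most of classical cryptography, imply one-way functions~\cite{IL89}. In quantum cryptography there are two prominent candidates for such a minimal primitive. An \emph{EFI pair} consists of two efficiently preparable states that are statistically far but computationally indistinguishable. EFI pairs are equivalent to quantum commitments~\cite{BCQ23}. A \emph{one-way puzzle} is a quantum sampler of a classical puzzle and a classical key, such that a valid key is hard to find from the puzzle. One-way puzzles follow from pseudorandom states and from key exchange over a classical channel~\cite{KT24,GMMY24}. Khurana and Tomer proved that they imply commitments~\cite{KT24}. The converse has remained open. It asks whether the hardness of distinguishing quantum states always yields a hard problem with classical challenges and answers.

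To separate the two primitives, one would like an oracle that solves every puzzle. Conditional probabilities are enough for this, since they let us sample a key bit by bit. However, an oracle that reports all of them is very strong.

\begin{observation}\label{obs:pp}
Suppose that a randomized polynomial-time machine with oracle $O$ takes any quantum oracle circuit $C$ and any prefix $u$ that $C^O$ outputs with positive probability, and returns a bit whose mean is within $\frac1{10}$ of the conditional probability that the next output bit is $1$. Then $\cl{PP}^O\subseteq\cl{BPP}^O$.
\end{observation}
\begin{proof}
The equality $\cl{PP}=\cl{PostBQP}$ relativizes~\cite{Aar05}. Let $C$ output the postselection bit followed by the answer bit, and take $u=1$. The conditional probability is at least $\frac23$ or at most $\frac13$, and repetition tells us which.
\end{proof}

Proving that commitments survive a $\cl{PP}$ oracle was suggested as a route to a separation in~\cite{CGG+23}. Lombardi, Ma and Wright proved security against one query to an \emph{arbitrary} oracle~\cite{LMW24}. Their guarantee cannot extend to polynomially many queries, given the recently announced solution of the unitary synthesis problem~\cite{Ope26,BRSL26}. A proof must therefore exploit some weakness of the particular oracle.

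There is room for such a weakness. A puzzle solver only needs to succeed on typical puzzles, whereas Observation~\ref{obs:pp} asks about a prefix that may be extremely unlikely. Such a prefix behaves like an off-promise query, and we are free to choose the answer. Miloschewsky, Podder and Rudolph~\cite{MPR26} show how much can depend on off-promise answers. In proving that $\cl{PromiseBQP}$ is self-low, they give each query its own random threshold and couple the resulting oracle to one that is independent of the set of ambiguous queries. We use this idea to build a puzzle solver that is insensitive to any single cryptographic key.

\subsection{Our results}

Our main result is the separation.

\begin{result}[Theorem~\ref{thm:main}]\label{res:main}
There is a classical oracle relative to which EFI pairs and statistically binding quantum commitments exist, but one-way puzzles do not.
\end{result}

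To our knowledge, no such separation was known against unrestricted adaptive queries, even with a unitary oracle. Besides~\cite{LMW24}, the closest work is that of Mantri~\cite{Man26}, whose oracle removes one-way puzzles and preserves an EFI pair against distinguishers that query classically, except for one final query.\footnote{We describe this preprint from memory. None of our proofs depends on it.} Quantum oracles are known to separate single-copy from many-copy pseudorandom states~\cite{CCS25}, and commitments from efficiently verifiable one-way state generators~\cite{BCN24,BMM+25}. With classical oracles, quantum cryptography is known to survive $\cl P=\cl{NP}$~\cite{KQST23,KQT25}, certain $\cl{QMA}$-aided adversaries~\cite{GKT26}, and $\cl P=\cl{QCMA}$~\cite{Cak26}. The last three works obtain many-copy pseudorandom states, so one-way puzzles exist in their settings.

Result~\ref{res:main} is a consequence of two stronger statements. The first gives universal extrapolation, in the spirit of Impagliazzo and Levin~\cite{IL90}, for all quantum circuits.

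\begin{result}[Theorem~\ref{thm:ext} and Corollary~\ref{cor:nopuzzles}]
Relative to the oracle $O$, one classical randomized polynomial-time algorithm extrapolates the output of every quantum oracle circuit, to any inverse-polynomial accuracy. Hence one-way puzzles do not exist even against classical attackers, and
\begin{align*}
\cl{PromiseBPP}^O=\cl{PromiseBQP}^O,\qquad \cl{SampBPP}^O=\cl{SampBQP}^O.
\end{align*}
\end{result}

As in~\cite{AIK22,KQST23,KQT25}, the oracle consists of random blocks, one for each key, and levels that answer questions about lower levels. We make two changes to the naive next-bit oracle. First, each conditional probability is computed in a \emph{blurred} world, where a small random fraction of the blocks is resampled. An entropy argument shows that the blurred probability is stable under weaker resampling, even for atypical prefixes. Second, the oracle only reveals how this probability compares with a random threshold.

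An answer can still be unstable when its threshold nearly equals the probability. We call this a tie. Each level sees only the leading digits of the thresholds below it, which allows us to apply the coupling of~\cite{MPR26} to many levels at once. We combine it with an adaptive exposure of heavy queries, similar to that of Agarwal and Ben-David~\cite{AB24}, and find that every circuit has negligible need for all but polynomially many ties. The extrapolator learns the ones that matter and hardwires their answers. This last step follows the heavy-query learners of~\cite{IR89,AC17}.

The second statement says that the same oracle leaves pseudorandomness intact for a bounded number of copies.

\begin{result}[Theorem~\ref{thm:prs}]
Relative to $O$, there is an efficient generator of $2n$-qubit states with $n$-bit keys such that no circuit of size $2^{n/200}$ distinguishes $\lceil n/1000\rceil$ copies from copies of a Haar-random state with advantage greater than $2^{-n/200}$.
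\end{result}

A linear number of copies is the right order, since pure states that are one-way given a sufficiently large linear number of copies yield one-way puzzles~\cite{KT24}. For the proof, we resample a small fraction of the blocks, including the one used in the challenge. Block resampling was used for $\cl{PH}$ oracles in~\cite{AIK22,KQT25}. Here the distinguisher's queries are correlated with the block through its quantum input, and we bound this correlation by hypercontractivity.

\subsection{Discussion}

Our oracle describes a world with useful quantum cryptography, even though classical computers can simulate and invert every efficient quantum process with classical inputs and outputs.

Three questions remain. First, our distinguishers may hold classical advice that depends on the oracle. Does security also hold against such quantum advice? Second, our oracle rules out one-way state generators with pure outputs, by~\cite{KT24}. Can a classical oracle also rule out the efficiently verifiable ones with mixed outputs, as the unitary oracle of~\cite{BCN24} does? Third, can commitments exist relative to a classical oracle with $\cl{BQP}=\cl{PP}$?

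\paragraph{AI Disclosure.} This manuscript, including its proofs, was produced by an AI system.

\section{Preliminaries}

We write $\TV$ for total variation distance. An oracle is a function $X:\bits^*\to\bits$, and its inputs are called \emph{addresses}. The set of addresses where $X$ and $Y$ differ is $\Delta(X,Y)$. A \emph{table} $\beta$ assigns bits to finitely many addresses, and $X[\beta]$ is $X$ overwritten by $\beta$. The table of the values of $X$ on a finite set $H$ is $X|_H$.

\subsection{Circuits and query weights}

Fix a finite universal gate set containing the Hadamard, NOT and Toffoli gates. An oracle gate maps $\ket{z,b}$ to $\ket{z,b\oplus X(z)}$. The \emph{size} of a circuit is the length of its description. We use a standard encoding in which every string of length $L$ describes a circuit on at most $L$ qubits, making at most $L$ queries to addresses of length at most $L$. Its classical output is padded with zeros to $L$ bits. A description can be padded to any greater length. Qubits start in $\ket0$ unless an input is specified, and a mixed input is purified by a register that the circuit never touches.

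For a run with oracle $X$, let $w^X_t(z)$ be the probability that measuring the address register just before query $t$ gives $z$. Put $w^X(z)=\sum_t w_t^X(z)$, and extend both functions to sets by summation. The total weight is at most $L$.

\begin{lemma}[Hybrid argument; In~\cite{BBBV97}]\label{lem:hybrid}
Run a circuit of size $L$ twice on the same input. Answer query $j$ of the first run with an oracle $X_j$, and all queries of the second run with $Y$. If $w_j$ are the weights of the first run, the Euclidean distance between the two states after $t$ queries is at most $2\sum_{j\le t}\sqrt{w_j(\Delta(X_j,Y))}$. In particular, if every $X_j$ equals $X$ and $\Delta=\Delta(X,Y)$, then
\begin{enumerate}
\item the two output distributions are within total variation distance $2\sqrt{L\,w^X(\Delta)}$, and
\item $w^Y(\Delta)\le 9L^2\,w^X(\Delta)$.
\end{enumerate}
\end{lemma}
The first item follows by Cauchy--Schwarz. For the second, the triangle inequality gives $\sqrt{w_t^Y(\Delta)}\le3\sqrt{L\,w^X(\Delta)}$ for every $t$.

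\subsection{Cryptographic primitives}

All algorithms in the following definitions have access to the oracle. Adversaries are families of circuits, which may be chosen depending on the oracle.

\begin{definition}[EFI pair~\cite{BCQ23}]
An EFI pair consists of two families of mixed states $\xi_{n,0},\xi_{n,1}$, preparable in uniform quantum polynomial time, whose trace distance is at least inverse polynomial, and which every polynomial-size adversary distinguishes with only negligible advantage.
\end{definition}

\begin{definition}[One-way puzzle~\cite{KT24}]
A one-way puzzle consists of a quantum polynomial-time sampler, which on input $1^n$ outputs classical strings $(\mathrm{puz},\mathrm{key})$, and a possibly inefficient verifier. The verifier accepts the sampled pair with all but negligible probability. Every polynomial-size adversary, given $\mathrm{puz}$, finds an accepted key with only negligible probability.
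\end{definition}

\subsection{Phase states}

Throughout, $c=c(n)=\lceil n/1000\rceil$. For $h:\bits^{2n}\to\bits$, let
\begin{align*}
\ket{\psi_h}=2^{-n}\sum_{x\in\bits^{2n}}(-1)^{h(x)}\ket x,\qquad \ket{\Psi_h}=\ket{\psi_h}^{\otimes c},\qquad \rho_n=\E_h\ket{\Psi_h}\bra{\Psi_h},
\end{align*}
where the expectation is over a uniformly random $h$.

\begin{theorem}[In~\cite{BS19}]\label{thm:haar}
The state $\rho_n$ is within trace distance $O(c^2/2^{2n})$ of the average of $c$ copies of a Haar-random state on $2n$ qubits.
\end{theorem}

\begin{lemma}\label{lem:moment}
For every positive semidefinite $M$, we have $\E_h\bra{\Psi_h}M\ket{\Psi_h}^2\le 9^c\,(\tr M\rho_n)^2$.
\end{lemma}
\begin{proof}
The real and imaginary parts of the entries of $\sqrt M\ket{\Psi_h}$ are real polynomials $P_j$ of degree at most $c$ in the signs $(-1)^{h(x)}$, and $\bra{\Psi_h}M\ket{\Psi_h}=\sum_jP_j^2$. Bonami's lemma~\cite[Chapter 9]{OD14} states that $\E P_j^4\le9^c(\E P_j^2)^2$. Hence
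\begin{align*}
\Big\|\sum_jP_j^2\Big\|_2\le\sum_j\|P_j^2\|_2\le3^c\sum_j\E P_j^2=3^c\tr M\rho_n.&\qedhere
\end{align*}
\end{proof}

\subsection{An entropy bound}

The following is a standard combination of the inequalities of Shearer and Pinsker.

\begin{lemma}\label{lem:entropy}
Let $R=(R_1,\dots,R_d)$ be independent random variables with finite ranges, and let $g=g(R)\in[e^{-\kappa},1]$. Let $W$ be a random set of indices, independent of $R$, that contains each index with probability $\alpha$. Then
\begin{align*}
\E\big|\E[g\mid W,R_W]-\E g\big|\le\sqrt{2\alpha\kappa}\,\E g.
\end{align*}
\end{lemma}
\begin{proof}
Let $P$ be the law of $R$, and let $Q$ have density $g/\E g$ with respect to $P$. Then $\KL(Q\|P)\le\kappa$. By the chain rule, $\KL(Q\|P)=\sum_i\kappa_i$, where $\kappa_i$ is the average divergence from $P_i$ of the law of $R_i$ under $Q$ given all earlier coordinates. By convexity, conditioning on fewer coordinates does not increase this average. Therefore the marginals on a fixed set $W$ satisfy $\KL(Q_W\|P_W)\le\sum_{i\in W}\kappa_i$, and the expectation of this sum is at most $\alpha\kappa$. The density of $Q_W$ with respect to $P_W$ is $\E[g\mid R_W]/\E g$. The claim follows from Pinsker's inequality $\|Q_W-P_W\|_1\le\sqrt{2\KL(Q_W\|P_W)}$ and Jensen's inequality.
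\end{proof}

\section{A stable completion of next-bit prediction}\label{sec:oracle}

In this section we define a distribution over oracles and prove the stability property used in both halves of the separation.

\subsection{The oracle}

For $m\ge3$, let $L_m=2^{2^m}$, so that $L_m\ge256$ and $L_{m+1}=L_m^2$. We use two kinds of addresses.
\begin{itemize}
\item A \emph{block address} is a string $0kx$ with $k\in\bits^n$ and $x\in\bits^{2n}$, for some $n\ge1$.
\item A \emph{coin address of level $m$} is a triple $(C,u,r)$, where $C,r\in\bits^{L_m}$ and $u$ is a string of length less than $L_m$. It is encoded as $1\,C\,u10^{L_m-|u|-1}\,r$.
\end{itemize}
A coin address of level $m$ has length $3L_m+1$. Thus a circuit of size $L_m$ can only reach coin addresses of level below $m$.

A \emph{seed} $\omega=(f,\theta)$ consists of a \emph{block} $f_k:\bits^{2|k|}\to\bits$ for every nonempty string $k$, and a \emph{threshold} $\theta_z\in[0,1)$ for every coin address $z$. In a random seed, all of these are uniform and independent.

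For $s\ge0$, let $N_s(f)$ be the distribution obtained by independently resampling each block with probability $1-e^{-s}$. For a function $g$ of the blocks, put $N_sg(f)=\E_{f'\sim N_s(f)}g(f')$. The \emph{$L$-cell} of a threshold is the interval $[j/L,(j+1)/L)$, with $j$ an integer, that contains it.

\begin{definition}[Blurring]
Let $L=L_m$. A sample $(f',\theta')$ from $\Blur_m(f,\theta)$ is obtained as follows. Draw $s\in[1/L,3/L]$ with density
\begin{align*}
\varphi(s)=\frac{L^2}{1-e^{-2L}}\exp\big(-2L^2|s-2/L|\big),
\end{align*}
and draw $f'\sim N_s(f)$. Independently, draw each $\theta'_z$ uniformly from the $L$-cell of $\theta_z$.
\end{definition}

\begin{definition}[The oracle $O_\omega$]\label{def:oracle}
Set $O_\omega(0kx)=f_k(x)$, and let $O_\omega$ be $0$ on strings that are not of either kind. The coin addresses are defined by induction on the level, for all seeds at once. For $C\in\bits^{L}$ with $L=L_m$, define a distribution on $y\in\bits^L$ by
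\begin{align*}
\pi^\omega_C(y)=(1-2^{-L})\E_{\omega'\sim\Blur_m(\omega)}\Pr[C^{O_{\omega'}}=y]+4^{-L}.
\end{align*}
For a shorter string $u$, let $\pi_C^\omega(u)$ be the probability that $y$ begins with $u$. For $z=(C,u,r)$, set
\begin{align*}
q_z(\omega)=\frac{\pi_C^\omega(u1)}{\pi_C^\omega(u)},\qquad O_\omega(z)=1\iff\theta_z<q_z(\omega).
\end{align*}
\end{definition}

The string $r$ only serves to provide many coins of the same bias. By induction, the definition has the following property.

\begin{observation}\label{obs:coarse}
If $z$ has level $\ell$, then $q_z(\omega)$ depends only on finitely many blocks and on the $L_\ell$-cells of the thresholds of level below $\ell$. Since cells are nested, it is determined by $f$ and the $L_m$-cells for any $m\ge\ell$.
\end{observation}

\subsection{Resampling blocks}

We first show that resampling very few blocks hardly changes $q_z$. This holds for every seed and every prefix.

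\begin{lemma}\label{lem:fixedrate}
Let $g$ be a function of finitely many blocks with values in $[4^{-L},1]$. For every $f$, every $s\ge1/L$ and every $\sigma>0$,
\begin{align*}
\E_{f'\sim N_\sigma(f)}\big|N_sg(f')-N_{s+\sigma}g(f)\big|\le\sqrt{6L^2\sigma}\;N_{s+\sigma}g(f).
\end{align*}
\end{lemma}
\begin{proof}
Put $a=1-e^{-(s+\sigma)}\ge1/(2L)$ and $b=1-e^{-\sigma}\le\sigma$. Independently for each relevant block $k$, let $R_k$ be a uniformly random value of that block with probability $a$, and $\bot$ otherwise. Regard $g$ as a function of $R$, by evaluating it on $f$ with $f_k$ replaced by $R_k$ whenever $R_k\neq\bot$. Its mean is $\bar g=N_{s+\sigma}g(f)$.

Let $W$ contain each block independently with probability $\alpha=b/a\le2L\sigma$, and let $J=\{k\in W:R_k\ne\bot\}$. The pair $(J,R_J)$ is a function of $(W,R_W)$. Lemma~\ref{lem:entropy} with $\kappa=3L/2$ and Jensen's inequality give
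\begin{align}
\E\big|\E[g\mid J,R_J]-\bar g\big|\le\sqrt{6L^2\sigma}\;\bar g.\label{eq:patch}
\end{align}
Let $f'$ be $f$ with the blocks in $J$ replaced by $R_J$. Each block lies in $J$ independently with probability $b$, so $f'\sim N_\sigma(f)$. Given $(J,R_J)$, each block outside $J$ is resampled independently with probability $(a-b)/(1-b)=1-e^{-s}$. Thus $\E[g\mid J,R_J]$ is the mean of $g$ when the noise $N_s$ is applied to $f'$ outside $J$.

To obtain $N_sg(f')$, we also apply the noise inside $J$. For fixed $J$, this is an averaging operator on $R_J$ that preserves its uniform distribution. By Jensen's inequality it does not increase the left side of~\eqref{eq:patch}.
\end{proof}

The two noise rates in Lemma~\ref{lem:fixedrate} differ by $\sigma$. The random choice of $s$ in $\Blur_m$ absorbs this difference.

\begin{lemma}\label{lem:stable}
For every seed $(f,\theta)$, every coin address $z$ of level $\ell$ and every $\sigma>0$,
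\begin{align*}
\E_{f'\sim N_\sigma(f)}\big|q_z(f',\theta)-q_z(f,\theta)\big|\le7L_\ell\sqrt\sigma.
\end{align*}
\end{lemma}
\begin{proof}
Write $L=L_\ell$, $z=(C,u,r)$ and $x=L^2\sigma$. We may assume $x\le1/16$, since otherwise the bound exceeds $1$. Fix $b\in\bits$ and let $G_b(f)=\pi_C^{(f,\theta)}(ub)$. By Definition~\ref{def:oracle}, $G_b(f)=\int\varphi(s)N_sg(f)\,ds$, where
\begin{align*}
g(f)=(1-2^{-L})\E_{\theta'}\Pr\big[C^{O_{(f,\theta')}}\text{ begins with }ub\big]+2^{-L-|u|-1}\in[4^{-L},1].
\end{align*}
Let $G_b^+=\int\varphi(s)N_{s+\sigma}g(f)\,ds$. Integrating Lemma~\ref{lem:fixedrate} gives $\E|G_b(f')-G_b^+|\le\sqrt{6x}\,G_b^+$. Moreover, with $\varphi$ extended by zero,
\begin{align*}
|G_b^+-G_b(f)|\le\int|\varphi(s-\sigma)-\varphi(s)|\,N_sg(f)\,ds.
\end{align*}
On $[1/L+\sigma,3/L]$ we have $|\varphi(s-\sigma)-\varphi(s)|\le(e^{2x}-1)\varphi(s)\le4x\varphi(s)$. What remains are two intervals of length $\sigma$, on which the integrand is at most $2L^2e^{-2L+2x}$. Together they contribute at most $5x\cdot4^{-L}\le5xG_b(f)$. Hence $|G_b^+-G_b(f)|\le9xG_b(f)$, and
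\begin{align}
\E|G_b(f')-G_b(f)|\le\big(\sqrt{6x}\,(1+9x)+9x\big)G_b(f)\le7\sqrt x\,G_b(f).\label{eq:relative}
\end{align}
Finally, let $q=q_z(f,\theta)$ and $q'=q_z(f',\theta)$. Since $q_z=G_1/(G_0+G_1)$,
\begin{align*}
(q'-q)\big(G_0(f)+G_1(f)\big)=(1-q')\big(G_1(f')-G_1(f)\big)-q'\big(G_0(f')-G_0(f)\big).
\end{align*}
Applying~\eqref{eq:relative} for both values of $b$ gives $\E|q'-q|\le7\sqrt x$.
\end{proof}

\subsection{Ties}

Next, we pass from the probabilities $q_z$ to the oracle answers. Fix $m$ and write $L=L_m$. A coin address $z$ of level below $m$ is \emph{tied} if
\begin{align*}
|\theta_z-q_z(\omega)|\le L^{-17}.
\end{align*}
Let $S$ be the set of tied addresses. A circuit chosen after the oracle may contain tied addresses in its description, so we must allow some exceptions.

\begin{definition}
A \emph{test at scale $m$} is a circuit of size $L$ that is run either on the all-zero state, or on some $\rho_n$ followed by zeros. A \emph{core} of the test is a set $Z$ of at most $L^{18}$ addresses of length at most $L$ such that
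\begin{align*}
w^{O_\omega}(S\setminus Z)\le4L^{-12}.
\end{align*}
\end{definition}

There are at most $(L+1)2^L\le4^L$ tests at scale $m$.

\begin{lemma}\label{lem:core}
With probability at least $1-2^{-L}$ over the seed, every test at scale $m$ has a core.
\end{lemma}
\begin{proof}
Write $O=O_\omega$. Condition on $f$ and on the $L$-cells of all thresholds of level below $m$. By Observation~\ref{obs:coarse}, this fixes $q_z$ at these levels, and the thresholds remain independent and uniform in their cells. Hence each address is tied with probability at most $p=2L^{-16}$.

We now use the coupling of~\cite[Theorem 5.1]{MPR26}. Define an oracle $F$ on addresses of length at most $L$ as follows. If $z\notin S$, let $F(z)=O(z)$. If $z\in S$, draw $F(z)$ afresh from the distribution of $O(z)$ conditioned on $z\notin S$. Then $F$ is independent of $S$. Condition on $F$ as well. The pairs consisting of $O(z)$ and the indicator of $z\in S$ are still independent across $z$, and $\Pr[z\in S]\le p$.

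Fix a test, and define a reference run starting with $Z_0=\emptyset$. Let $v_t(z)$ be the weights of this run just before query $t$, and set
\begin{align*}
Z_t=Z_{t-1}\cup\{z:v_t(z)\ge L^{-17}\}.
\end{align*}
Answer query $t$ with $F[O|_{Z_t}]$. Each step adds at most $L^{17}$ addresses, so the final set $Z$ has at most $L^{18}$ elements.

Both $v_t$ and $Z_t$ are determined by adaptively exposing the pairs in $Z_{t-1}$. Given this exposure, the addresses outside $Z_t$ are tied independently with probability at most $p$, and each has weight below $L^{-17}$. Using $e^y\le1+2y$ for $y\in[0,1]$, we get $\E\exp(L^{17}v_t(S\setminus Z_t))\le\exp(2pL^{17})=e^{4L}$. By Markov's inequality,
\begin{align*}
\Pr\big[v_t(S\setminus Z_t)>L^{-15}\big]\le e^{4L-L^2}.
\end{align*}
A union bound over $4^L$ tests and $L$ steps shows that none of these events occurs, except with probability $2^{-L}$.

Suppose that none occurs. The oracle used at step $t$ differs from $O$ only on $S\setminus Z_t$. By Lemma~\ref{lem:hybrid}, the reference run and the run with $O$ are within distance $2(t-1)L^{-15/2}$ just before query $t$. Therefore $w_t^O(S\setminus Z)\le(2t-1)^2L^{-15}\le4L^{-13}$. Summing over $t$ shows that $Z$ is a core.
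\end{proof}

\begin{definition}
A seed is \emph{good at scale $m$} if every test at scale $m$ has a core and, for every $C$ and $u$ of level $m$,
\begin{align}
\Big|\Pr_r[O_\omega(C,u,r)=1]-\frac{\pi^\omega_C(u1)}{\pi^\omega_C(u)}\Big|\le2^{-L_m/4}.\label{eq:coins}
\end{align}
\end{definition}

\begin{lemma}\label{lem:good}
With probability $1$, the seed is good at all but finitely many scales.
\end{lemma}
\begin{proof}
Given the blocks and the thresholds of level below $m$, the $2^L$ bits $O_\omega(C,u,r)$ are independent with mean $\pi_C^\omega(u1)/\pi_C^\omega(u)$. By Hoeffding's inequality and a union bound, \eqref{eq:coins} fails for some $(C,u)$ with probability at most $4^L\cdot2\exp(-2\cdot2^{L/2})\le2^{-L}$. Combine this with Lemma~\ref{lem:core} and the Borel--Cantelli lemma.
\end{proof}

We arrive at the main statement of the section. Once a core is hardwired, a test barely notices a small perturbation of the seed.

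\begin{theorem}\label{thm:robust}
Let $\omega=(f,\theta)$ be a seed, $O=O_\omega$ and $L=L_m$. Let $H$ be a finite set containing a core of some test at scale $m$. Draw $f'\sim N_\sigma(f)$ with $0<\sigma\le3L^{-64}$, and let each $\theta'_z$ be any point of the $L^{64}$-cell of $\theta_z$. Then, for $Y=O_{(f',\theta')}[O|_H]$, the weights of the test satisfy
\begin{align*}
\E\,w^O\big(\Delta(O,Y)\big)\le5L^{-12}.
\end{align*}
\end{theorem}
\begin{proof}
The two oracles agree on $H$, and the tied addresses outside $H$ have weight at most $4L^{-12}$. The answer at a block address changes with probability at most $\sigma$.

Let $z$ be a coin address of level below $m$ that is not tied. We have $|\theta_z'-\theta_z|\le L^{-64}$, and $q_z(f',\theta')=q_z(f',\theta)$ by Observation~\ref{obs:coarse}. So the answer at $z$ changes only if $q_z$ moves by at least $L^{-17}/2$. By Lemma~\ref{lem:stable} and Markov's inequality, this has probability at most $14L^{18}\sqrt\sigma\le25L^{-14}$.

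The weights $w^O$ do not depend on the perturbation and sum to at most $L$. Hence the addresses that are not tied contribute at most $25L^{-13}\le L^{-12}$ in expectation.
\end{proof}

\section{A relativized world without one-way puzzles}

The oracle describes blurred output distributions, whereas we need the true one. Theorem~\ref{thm:robust} relates the two when a core is hardwired. We show that a classical algorithm can learn enough of a core.

Fix a seed $\omega$ that is good at scales $m$ and $m+6$, where $m$ is sufficiently large. Write $O=O_\omega$, $L=L_m$ and $L'=L_{m+6}=L^{64}$. Let $C$ be a circuit of size $L$ that makes $T$ queries, and let $\mu$ be the output distribution of $C^O$.

For a set $H$ of at most $L^{23}$ addresses of length at most $L$, let $C_H$ be the circuit that, with oracle $X$, runs $C$ with oracle $X[O|_H]$. Let $C_{H,t}$ be the circuit that stops this run just before query $t$ and outputs the measured address. Each has $O(L^{25})$ gates, so we may regard it as a circuit of size $L'$. Its description is computable with $|H|$ classical queries to $O$. We only use the first $L$ output bits of these circuits, and we write $\pi_{C_H}$ and $\pi_{C_{H,t}}$ for the corresponding marginals of the distributions in Definition~\ref{def:oracle}.

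Given such a circuit $C'$ and a prefix $u$, we can append the bit $O(C',u,r)$ for a fresh uniform $r$, and repeat until we have $L$ bits. By~\eqref{eq:coins}, this samples $\pi_{C'}$ conditioned on $u$ up to error $L2^{-L'/4}$. We use this sampler in the following procedure.

\begin{quote}
\textbf{Learning procedure.}
\begin{enumerate}
\item Set $H=\emptyset$. If $T=0$, output $H$.
\item Choose $i\in\{0,\dots,L^{23}-1\}$ uniformly.
\item Repeat $i$ times: choose $t\in\{1,\dots,T\}$ uniformly, sample an address from $\pi_{C_{H,t}}$, and add it to $H$.
\item Output $H$.
\end{enumerate}
\end{quote}

\begin{lemma}\label{lem:learn}
The output of the learning procedure satisfies $\E_H\TV(\pi_{C_H},\mu)\le4L^{-3/2}$.
\end{lemma}
\begin{proof}
If $T=0$, the distance is at most $2^{-L'}$. Otherwise, let $Z$ be a core of $C$. For $\omega'\sim\Blur_{m+6}(\omega)$, define
\begin{align*}
Y_H=O_{\omega'}[O|_H],\qquad a(H)=\E_{\omega'}w^{Y_H}(Z\setminus H),
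\end{align*}
where the weights are those of $C$. Imagine running all $L^{23}$ rounds, and let $H_j$ be the set after $j$ rounds. The next round samples an address from the distribution $\E_{\omega'}w^{Y_{H_j}}(\cdot)/T$, up to error $2^{-L'}+L2^{-L'/4}\le2^{-L}$. It therefore adds a new element of $Z$ with probability at least $a(H_j)/T-2^{-L}$. At most $|Z|\le L^{18}$ rounds can do so. Averaging over the stopping round $i$,
\begin{align*}
\E_H a(H)\le T\,(L^{-5}+2^{-L})\le2L^{-4}.
\end{align*}

We compare the runs of $C$ with $Y_H$, with $Y_{H\cup Z}$ and with $O$. The first two oracles differ only on $Z\setminus H$. By Lemma~\ref{lem:hybrid} and Jensen's inequality, their output distributions are at expected distance at most $2\sqrt{2L^{-3}}\le3L^{-3/2}$. The blur at level $m+6$ uses a noise rate of at most $3L^{-64}$ and preserves $L^{64}$-cells, so Theorem~\ref{thm:robust} applies to $Y_{H\cup Z}$. Hence the last two output distributions are at expected distance at most $2\sqrt{5L^{-11}}$. Finally, $\pi_{C_H}$ is within $2^{-L'}$ of the average over $\omega'$ of the first output distribution. The three errors sum to at most $4L^{-3/2}$.
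\end{proof}

\begin{theorem}[Universal extrapolation]\label{thm:ext}
For almost every seed $\omega$, there is a classical randomized polynomial-time algorithm $\Ext$ with oracle $O=O_\omega$ that has the following property. Let $C$ be any quantum oracle circuit, $\mu$ the output distribution of $C^O$, $e\ge1$ an integer, and $j\ge0$ at most the output length. If $u$ consists of the first $j$ bits of a sample from $\mu$, then $\Ext^O(C,1^e,u)$ is a string that extends $u$, and its distribution is within $1/e$ of $\mu$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:good}, the seed is good at all scales from some sufficiently large $m_0$ on. The algorithm takes the least $m\ge m_0$ with $L=L_m\ge\max(|C|,e)$. Thus $L$ is bounded by a constant or by $\max(|C|,e)^2$. It pads $C$ to size $L$, runs the learning procedure to obtain $H$, samples from $\pi_{C_H}$ conditioned on $u$, and discards the padding. This takes time polynomial in $L$.

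The set $H$ is independent of $u$, so fix it. If $u$ were a prefix of a sample from $\pi_{C_H}$, exact conditional sampling would produce $\pi_{C_H}$. Drawing $u$ from $\mu$ changes the result by at most $\TV(\pi_{C_H},\mu)$. By Lemma~\ref{lem:learn}, the distance of the output from $\mu$ is at most
\begin{align*}
2\E_H\TV(\pi_{C_H},\mu)+L2^{-L'/4}\le8L^{-3/2}+2^{-L}\le\frac1L.&\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor:nopuzzles}
For almost every seed, one-way puzzles do not exist relative to $O=O_\omega$, even against classical attackers. Moreover, $\cl{SampBPP}^O=\cl{SampBQP}^O$ and $\cl{PromiseBPP}^O=\cl{PromiseBQP}^O$.
\end{corollary}
\begin{proof}
Let $C_n$ be the circuit of a sampler on input $1^n$. Encode the puzzle and the key with fixed lengths, and place the puzzle first. Then $\Ext^O(C_n,1^n,\mathrm{puz})$ returns a pair $(\mathrm{puz},\mathrm{key}')$ whose distribution is within $1/n$ of that of an honest pair. Every verifier, efficient or not, accepts the two with probabilities that differ by at most $1/n$. For the two equalities, hardwire the input into the quantum circuit and call $\Ext$ with the empty prefix.
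\end{proof}

\section{Pseudorandom states and commitments}

The state for a key $k\in\bits^n$ is $\ket{\psi_{f_k}}$. It is prepared exactly with Hadamard gates and one query to the block addresses. We show that $c$ copies of it are pseudorandom.

Let $n$ be sufficiently large, and let $m$ be least with $L=L_m\ge2^{n/200}$. Then $L<2^{n/100}$, so
\begin{align*}
2^n>L^{100}\qquad\text{and}\qquad9^c\le L.
\end{align*}
Consider a circuit $D$ of size $L$ and an oracle $X$. Write $a^{X,h}$ and $w^{X,h}$ for its acceptance probability and query weights on input $\ket{\Psi_h}$. The same quantities on input $\rho_n$ are $a^X=\E_ha^{X,h}$ and $w^X=\E_hw^{X,h}$.

\subsection{Queries that depend on the challenge}

Theorem~\ref{thm:robust} only controls the weights on input $\rho_n$. To transfer it to a particular challenge, define the \emph{excess weight}
\begin{align*}
\eta^X(h)=\sum_z\max\big(0,\;w^{X,h}(z)-L^6w^X(z)\big)\in[0,L].
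\end{align*}
For every set $\Delta$, including one that depends on $h$,
\begin{align}
w^{X,h}(\Delta)\le L^6\,w^X(\Delta)+\eta^X(h).\label{eq:excess}
\end{align}

\begin{lemma}\label{lem:excess}
For every fixed oracle $X$, we have $\E_h\eta^X(h)\le L^{-4}/4$.
\end{lemma}
\begin{proof}
For each $z$ there is a positive semidefinite $M_z$ with $w^{X,h}(z)=\bra{\Psi_h}M_z\ket{\Psi_h}$. Addresses with $w^X(z)=0$ contribute nothing. For the others, use $\max(0,y-b)\le y^2/(4b)$ and Lemma~\ref{lem:moment}:
\begin{align*}
\E_h\eta^X(h)\le\sum_z\frac{9^c\,w^X(z)^2}{4L^6\,w^X(z)}\le\frac{9^cL}{4L^6}\le\frac{L^{-4}}4.&\qedhere
\end{align*}
\end{proof}

\subsection{Security against all small circuits}

\begin{lemma}\label{lem:secure}
The probability that $\omega$ is good at scale $m$ and some circuit $D$ of size $L$ satisfies
\begin{align}
\Big|\E_{k\in\bits^n}a^{O_\omega,f_k}-a^{O_\omega}\Big|\ge\frac1{2L}\label{eq:broken}
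\end{align}
is less than $2^{-L}$.
\end{lemma}
\begin{proof}
Suppose otherwise. To each such seed, associate the first triple consisting of a circuit $D$ satisfying~\eqref{eq:broken}, the sign of the difference, and the table $\beta=O_\omega|_Z$ for a core $Z$ of the test that runs $D$ on $\rho_n$. There are at most $2^{L+1}\cdot2^{(L+3)L^{18}}$ triples. Hence one fixed triple is associated with an event $\mathcal E$ of probability at least $2^{-L^{20}}$. From now on, $D$ and $\beta$ are those of this triple.

Consider the following experiment, at first without conditioning. Draw a seed $\omega=(f,\theta)$ and $f'\sim N_\sigma(f)$ with $\sigma=L^{-64}$. Let $J$ be the set of keys in $\bits^n$ whose blocks were resampled. Put
\begin{align*}
O=O_\omega,\qquad Y=O_{(f',\theta)}[\beta],\qquad\Delta=\Delta(O,Y).
\end{align*}
Let $k$ be uniform in $J$, or uniform in $\bits^n$ if $J$ is empty. By symmetry, $k$ is uniform in $\bits^n$ and independent of $\omega$.

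Let $\mathcal G$ be the event that $|J|\ge L^{31}$ and
\begin{align*}
\Big|\frac1{|J|}\sum_{j\in J}a^{Y,f_j}-a^Y\Big|\le L^{-5},\qquad\frac1{|J|}\sum_{j\in J}\eta^Y(f_j)\le\E_h\eta^Y(h)+L^{-4}.
\end{align*}
The mean of $|J|$ is at least $L^{36}/2$, so the Chernoff bound gives $\Pr[|J|<L^{31}]\le\exp(-L^{36}/16)$. Given $(f',\theta,J)$, the oracle $Y$ is fixed and the old blocks $(f_j)_{j\in J}$ are uniform and independent. When $|J|\ge L^{31}$, Hoeffding's inequality shows that each displayed condition fails with probability at most $2\exp(-2L^{21})$. Therefore
\begin{align}
\Pr[\neg\mathcal G\mid\mathcal E]\le2^{L^{20}}\cdot5\exp(-2L^{21})\le2^{-L}.\label{eq:typical}
\end{align}

All remaining expectations are conditioned on $\mathcal E$. This event depends only on $\omega$, so $k$ is still uniform and independent of $\omega$. Since the sign in~\eqref{eq:broken} is fixed on $\mathcal E$,
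\begin{align}
\big|\E[a^{O,f_k}-a^O]\big|\ge\frac1{2L}.\label{eq:lower}
\end{align}
For every seed in $\mathcal E$, the table $\beta$ lists the values of $O$ on a core. Theorem~\ref{thm:robust} thus gives $\E w^O(\Delta)\le5L^{-12}$. We bound the three terms of
\begin{align*}
a^{O,f_k}-a^O=(a^{O,f_k}-a^{Y,f_k})+(a^{Y,f_k}-a^Y)+(a^Y-a^O).
\end{align*}

For the first term, Lemma~\ref{lem:excess} and~\eqref{eq:typical} give $\E\eta^Y(f_k)\le L^{-4}/4+L^{-4}+L2^{-L}\le2L^{-4}$. The second item of Lemma~\ref{lem:hybrid} gives $\E w^Y(\Delta)\le45L^{-10}$. By~\eqref{eq:excess},
\begin{align*}
\E w^{Y,f_k}(\Delta)\le L^6\cdot45L^{-10}+2L^{-4}=47L^{-4}.
\end{align*}
Apply the first item of Lemma~\ref{lem:hybrid} to the run with $Y$ on input $\ket{\Psi_{f_k}}$. With Jensen's inequality, this yields $\E|a^{O,f_k}-a^{Y,f_k}|\le2\sqrt{47L^{-3}}\le14L^{-3/2}$.

For the second term, the definition of $\mathcal G$ and~\eqref{eq:typical} give $|\E[a^{Y,f_k}-a^Y]|\le L^{-5}+2^{-L}$. For the third, Lemma~\ref{lem:hybrid} gives $\E|a^Y-a^O|\le2\sqrt{5L^{-11}}$. The three bounds sum to at most $15L^{-3/2}$, which contradicts~\eqref{eq:lower} once $L>900$.
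\end{proof}

\begin{theorem}\label{thm:prs}
For almost every seed $\omega$ and all sufficiently large $n$, the following holds relative to $O_\omega$. Every circuit of size at most $2^{n/200}$ distinguishes $\ket{\psi_{f_k}}^{\otimes c}$, for uniform $k\in\bits^n$, from $c$ copies of a Haar-random state with advantage at most $2^{-n/200}$.
\end{theorem}
\begin{proof}
The bounds of Lemma~\ref{lem:secure} are summable over $n$, since $L\ge2^{n/200}$. By Lemma~\ref{lem:good} and the Borel--Cantelli lemma, with probability $1$ there are only finitely many $n$ for which some circuit satisfies~\eqref{eq:broken}. For the other large $n$, Theorem~\ref{thm:haar} bounds the advantage by $1/(2L)+O(c^2/2^{2n})\le2^{-n/200}$.
\end{proof}

The separation now follows.

\begin{theorem}\label{thm:main}
There is a classical oracle $O$ relative to which EFI pairs and statistically binding, computationally hiding quantum commitments exist, while one-way puzzles do not exist, $\cl{PromiseBPP}^O=\cl{PromiseBQP}^O$, and $\cl{SampBPP}^O=\cl{SampBQP}^O$.
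\end{theorem}
\begin{proof}
Fix a seed for which Corollary~\ref{cor:nopuzzles} and Theorem~\ref{thm:prs} both hold, and let $O=O_\omega$. Define
\begin{align*}
\xi_{n,0}=2^{-n}\sum_{k\in\bits^n}\ket{\psi_{f_k}}\bra{\psi_{f_k}},\qquad\xi_{n,1}=2^{-2n}I.
\end{align*}
Both states, together with purifications, are efficiently preparable with $O$. The first has rank at most $2^n$, so their trace distance is at least $1-2^{-n}$. One copy of a Haar-random state averages to $\xi_{n,1}$, so they are computationally indistinguishable by Theorem~\ref{thm:prs}. Thus they form an EFI pair. The standard scheme of~\cite{BCQ23} commits to $b$ by sending $\xi_{n,b}$ and opens by sending the purifying register. It is hiding by indistinguishability, and statistically binding because the trace distance is exponentially close to $1$.
\end{proof}

\end{document}
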